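# Collisions of Polynomials in Positive Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study identities $g\circ h=g^*\circ h^*$ between polynomials in characteristic $p$. First we extend Ritt's second theorem to arbitrary pairs of degrees, removing the coprimality hypothesis. Then we determine the identities that connect all complete decompositions of a polynomial, apart from finitely many monodromy groups in characteristic $p\le 73$. Finally we classify, for every $p$ and without exceptions, all collisions whose degree is a power of $p$. Such a classification was known at degree $p^2$.

## 1. Introduction

A polynomial may be a composition in several ways. How are its decompositions related? Ritt (1922) answered this over $\mathbb C$. His first theorem says that two complete decompositions have the same degrees up to order. His second theorem lists the identities in which two components of coprime degrees change places. In characteristic $p$ the first theorem fails (Dorey & Whaples 1974). The second survives when the derivatives are nonzero (Zannier 1993), but it says nothing when $p$ divides both degrees.

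The smallest such case is degree $p^2$. Blankertz (2011) classified the collisions there, proving a conjecture of von zur Gathen, Giesbrecht & Ziegler (2010). Blankertz, von zur Gathen & Ziegler (2013) added a normal form and an exact count. They constructed the same families at degree $r^2$ for each power $r$ of $p$, but their classification covers only $r=p$. Beyond this, I know of results for additive and subadditive polynomials (Ore 1933; Coulter, Havas & Henderson 2004) and of criteria for the existence of a common composite (Beals, Wetherell & Zieve 2009), but of no general classification.

Section 2 fixes the language. Section 3 proves Ritt's second theorem with no condition on the two degrees (Theorem 3.5). Three families occur.

Section 4 treats collisions with indecomposable left components, which generate all the others. Theorem 4.3 lists them in every degree for $p>73$. For $p\le73$ it leaves a finite set of monodromy groups, for which I have not determined the collisions.

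Section 5 classifies all collisions of degree $p^\nu$, for all $p$ and $\nu$ (Theorem 5.1). It follows that Ritt's first theorem holds in these degrees. We also determine the polynomials of these degrees that decompose only over an extension of their ground field, a case left open by Guralnick & Zieve (2010). Sections 4 and 5 depend on the classification of finite simple groups, and Section 3 does not.

## 2. Decompositions

Let $K$ be an algebraically closed field of characteristic $p>0$. The letter $r$ denotes a power of $p$, and $\mu_e$ is the group of $e$-th roots of unity, for $p\nmid e$. All components are assumed to have nonzero derivative. Nothing is lost over $K$, because a component $x^p$ can be moved to the right by applying Frobenius to the coefficients, and then cancelled.

**Definition 2.1.** A *collision* is an identity $f=g\circ h=g^*\circ h^*$ in $K[x]$ with $f'\ne0$. We write $m=\deg g$ and $n=\deg g^*$. It is a *swap* if $K(h,h^*)=K(x)$, $\deg h^*=m\ge2$ and $\deg h=n\geq 2$. Two collisions are *equivalent* if they differ by interchanging the two sides, by composing $f$ with linear polynomials, or by inserting a linear polynomial and its inverse between components.

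Call a finite separable extension $M\mid K(t)$ *polynomial* if $M=K(\beta)$ with $t=g(\beta)$ for some $g\in K[x]$. Equivalently, $M$ has genus zero and a single place over $\infty$. We apply adjectives to $g$ and $M$ interchangeably. An intermediate field of a polynomial extension splits it into two polynomial extensions (Fried & MacRae 1969).

A collision therefore amounts to a polynomial extension $K(\alpha)\mid K(t)$, where $t=f(\alpha)$, with two intermediate fields
$$M=K(h(\alpha)),\qquad N=K(h^*(\alpha)).$$
It is a swap exactly when $M$ and $N$ are linearly disjoint proper extensions of $K(t)$ with $MN=K(\alpha)$. In particular, a swap is determined by its left components up to equivalence.

The *monodromy group* of $g$ is the Galois group of $g-t$ over $K(t)$. The *type* of $g$ at $c\in K$ is the list of root multiplicities of $g-c$. Its entries, called *parts*, are the orbit lengths of an inertia group over $c$. In a type, $e^k$ means $k$ parts equal to $e$.

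We will use three elementary facts.

- If $p\mid\deg g$, then $\deg g'\le\deg g-2$. By the chain rule, a polynomial of degree $r$ with $\deg g'=r-2$ is therefore indecomposable.
- Every finite subgroup of the group $\mathrm{AGL}_1(K)$ of linear polynomials is conjugate to some $W\rtimes\mu_e=\{\zeta x+b:\zeta\in\mu_e,\ b\in W\}$, where $W\subset K$ is a finite vector space over $\mathbb F_p(\mu_e)$.
- A cyclic polynomial extension of degree $d>1$ prime to $p$ is given by $x^d$ up to linear composition. It has exactly one finite branch point.

**Definition 2.2.** A polynomial $g$ is *$e$-subadditive* if $g(x^e)=a^e$, where $p\nmid e$ and $a$ is additive with $a'\ne0$. It is *affine* if the splitting field of $g-t$ is polynomial.

A nonlinear $e$-subadditive polynomial has splitting field $M(t^{1/e})$, with group $\ker a\rtimes\mu_e$. It has no finite branch point if $e=1$. Otherwise $0$ is its only finite branch point, and the type there is $(e^k,1)$.

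**Lemma 2.3.** *The following are equivalent.*

1. *$g$ is affine.*
2. *The monodromy group of $g$ embeds in $\mathrm{AGL}_1(K)$.*
3. *Up to linear composition, $g=g_0^\delta$ with $g_0$ subadditive, possibly linear, and $p\nmid\delta$.*

*Proof.* The Galois group of a polynomial extension acts by linear polynomials, so (1) implies (2).

Assume (2). Let $L$ be the splitting field, $W$ the translation subgroup, and $\Delta$ the stabilizer of a root. The group $W\Delta$ is normal with cyclic quotient. So we may write $g=g_0^\delta$ and $L^{W\Delta}=K(z)$ with $z^\delta=t$. Suppose $g_0$ is not linear. Its monodromy group is $\overline W\rtimes\mu_e$, acting naturally on $\overline W=W/(W\cap\Delta)$. Put $r=|\overline W|$.

An inertia group of $g_0$ over $c\in K$ contains no nontrivial translation, since otherwise $g_0-c$ is a $p$-th power. Each finite branch point thus has a type $(e'^{\,k},1)$ and contributes at least $(r-1)/2$ to $\deg g_0'\le r-2$. So there is at most one, say $c$. It follows that $L^W=K((z-c)^{1/e})$ and $e'=e$. If $e,\delta>1$, then $c=0$, because $L^W$ is Galois over $K(t)$. In the other cases we can arrange $c=0$. After a shift, $g_0=xq^e$. The polynomial $a=xq(x^e)$ defines the Galois $p$-extension $L^{W\cap\Delta}\mid L^W$, so it is additive. This gives (3).

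Assume (3), so that $g(x^e)=a^{e\delta}$. By Ore (1933), the additive polynomials $\zeta a$ with $\zeta\in\mu_{e\delta}$ are left components of one additive polynomial $\hat a$. Cancelling right components $x^p$ makes $\hat a'\neq0$. If $\hat a(\xi)^{e\delta}=t$, then $K(\xi)$ contains all roots of $g-t$. This gives (1). ∎

## 3. A taxonomy of swaps

The case of coprime degrees is known.

**Fact 3.1** (Zannier 1993). *In a swap with $\gcd(m,n)=1$, either one left component is a power $x^d$ up to linear composition, or the swap is equivalent to $\mathsf D_m\circ\mathsf D_n=\mathsf D_n\circ\mathsf D_m$. Here $\mathsf D_d(x+x^{-1})=x^d+x^{-d}$.*

In the second case $p\nmid mn$, since the derivatives are nonzero.

Like Dorey & Whaples (1974), Zannier (1993) and Blankertz (2011), we will compare the finite ramification of $g$ and $g^*$. That comparison gives no information when there are no finite branch points, so we add a Hermitian form on characters. It is the Euler characteristic of a tensor product, and its use is modelled on the rigidity argument of Katz (1996). Bushnell & Henniart (2017) prove related local inequalities for conductors. Li (2026) uses the constituents of the permutation character in a related way for exceptional polynomials.

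### 3.1. Preliminaries

Let $L\mid K(t)$ be a finite Galois extension containing the fields under discussion, with group $G$. For a collision, let $H$, $A$, $B$ be the subgroups fixing $K(\alpha)$, $M$, $N$.

Fix a place of $L$ over each $c\in K\cup\{\infty\}$, with lower ramification groups $G_{c,0}\supseteq G_{c,1}\supseteq\cdots$. Put $I=G_{\infty,0}$ and $P=G_{\infty,1}$. Then $G=HI$, the $p$-group $P$ is normal in $I$, and $I/P$ is cyclic of order prime to $p$. On a transitive $I$-set of size $d$, the number of $P$-orbits is thus the prime-to-$p$ part $d_{p'}$.

**Lemma 3.2.** *If a collision satisfies $M\cap N=K(t)$, then $\gcd(m,n)$ is a power of $p$.*

*Proof.* We follow Beals, Wetherell & Zieve (2009). We have $A=H(I\cap A)$ and $B=H(I\cap B)$. Hence $J=\langle I\cap A,I\cap B\rangle$ permutes with $H$, and $HJ=\langle A,B\rangle=G$. Since $J\supseteq I\cap H$, we get $J=I$. The images of $I\cap A$ and $I\cap B$ generate the cyclic group $I/P$, so their indices $m_{p'}$ and $n_{p'}$ are coprime. ∎

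From now on, the index $i$ of $G_{c,i}$ runs over $i\ge0$ for finite $c$, but over $i\ge1$ for $c=\infty$. For $\sigma\neq1$ put
$$\rho_c(\sigma)=\frac{\#\{i:\sigma\in G_{c,i}\}}{|G_{c,0}|},\qquad \rho=\sum_c\rho_c .$$
For complex class functions define
$$\mathcal E(\chi)=\chi(1)-\sum_{\sigma\ne1}\rho(\sigma)\bigl(\chi(1)-\chi(\sigma)\bigr),\qquad[\chi,\psi]=\mathcal E(\chi\bar\psi).$$
The usual inner product on a subgroup $U$ is written $\langle\ ,\ \rangle_U$.

**Lemma 3.3.**

1. *If $\pi$ is the permutation character of an intermediate field $E$, then $\mathcal E(\pi)\le1$. Equality holds exactly when $E$ is polynomial.*
2. *For irreducible $\chi$ and $\psi$, the number $[\chi,\psi]$ is an integer not exceeding $\langle\chi,\psi\rangle_G$.*
3. *If $\chi(1)=0$, then $[\chi,\chi]=\sum_{\sigma\neq1}\rho(\sigma)|\chi(\sigma)|^2$.*

*Proof.* Let $\mathfrak a_c$ denote the Artin conductor at $c$. Restoring the omitted term $(c,i)=(\infty,0)$ gives
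$$\mathcal E(\chi)=2\chi(1)-\sum_c\mathfrak a_c(\chi)-\langle\chi,1\rangle_I .$$
By the Hurwitz formula, $\mathcal E(\pi)$ equals $2-2\,\mathrm{genus}(E)$ minus the number of places of $E$ over $\infty$. This proves (1).

Let $\eta$ be the character of $G$ on the first $\ell$-adic homology of the curve of $L$, where $\ell\ne p$. Weil's formula (Serre 1979, VI §4) says that
$$\sum_c\mathfrak a_c(\chi)-2\chi(1)+2\langle\chi,1\rangle_G=\langle\chi,\eta\rangle_G.$$
Hence
$$[\chi,\psi]=2\langle\chi,\psi\rangle_G-\langle\chi,\psi\rangle_I-\langle\chi\bar\psi,\eta\rangle_G .$$
This proves (2), because $\langle\chi,\psi\rangle_I\ge\langle\chi,\psi\rangle_G$. Part (3) is immediate. ∎

Let $Z$ and $Z^*$ be the sets of roots of $g-t$ and $g^*-t$, with permutation characters $\pi$ and $\pi^*$. Write $o_{c,i}$ for the number of orbits of $G_{c,i}$, and put
$$D_c(g,g^*)=\sum_{\sigma\ne1}\rho_c(\sigma)(m-\pi(\sigma))\pi^*(\sigma)=\sum_i\frac{|G_{c,i}|}{|G_{c,0}|}\bigl(m\,o_{c,i}(Z^*)-o_{c,i}(Z\times Z^*)\bigr).\tag{3.1}$$
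All summands are nonnegative. Since $\mathcal E(\pi^*)=1$, we have
$$\sum_cD_c(g,g^*)=m-[\pi,\pi^*].\tag{3.2}$$
Let $(e_i)$ and $(e_j^*)$ be the types at a finite $c$. The product of two orbits of lengths $e$ and $e^*$ splits into at most $\gcd(e,e^*)$ orbits. The summand of $G_{c,0}$ in (3.1) therefore gives
$$D_c(g,g^*)\ge T_c(g,g^*):=\sum_{i,j}\bigl(e_i-\gcd(e_i,e_j^*)\bigr).\tag{3.3}$$
The finite Artin conductors of $\pi$ add up to $\deg g'$. In a swap, $\pi\pi^*$ is the permutation character of $f$, so
$$\sum_{c\ne\infty}D_c(g,g^*)=\deg f'-m\deg (g^*)'=\deg (h^*)'.\tag{3.4}$$

Call a part $e$ of $g$ *good* if it divides all but at most one of the $e_j^*$. Put
$$w(e)=\sum_j\bigl(e-\gcd(e,e_j^*)\bigr)-e,$$
so that $T_c(g,g^*)=m+\sum_iw(e_i)$. The next estimate is the one used by Dorey & Whaples and by Blankertz.

**Lemma 3.4.** *Suppose that the $e_j^*$ have gcd $1$. Then $w(e)=-1$ if $e$ is good, and $w(e)\ge0$ otherwise.*

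*Proof.* The case $e=1$ is clear. If $e>1$ is good, the one part that it does not divide is coprime to it. If $e$ is not good, two of the summands are at least $e/2$. ∎

### 3.2. Swaps of arbitrary degrees

For a finite group $\Gamma$ of linear polynomials, let $\Pi_\Gamma=\prod_{\gamma\in\Gamma}\gamma(x)$. It generates the fixed field of $\Gamma$ in $K(x)$.

**Theorem 3.5.** *Up to equivalence, the swaps are exactly the following identities, with $m,n\ge2$.*

**(A)** *Let $\Sigma$ and $\Delta\subset\Gamma$ be finite groups of linear polynomials, and let $\iota:\Sigma\to\Gamma$ be an embedding with $\Gamma=\Delta\,\iota(\Sigma)$. Let $\phi\in K[x]$ satisfy $\phi'\ne0$ and $\phi\circ\sigma=\iota(\sigma)\circ\phi$ for all $\sigma\in\Sigma$. With $\Sigma_0=\iota^{-1}(\Delta)$, the components are defined by*
$$g\circ\Pi_\Delta=\Pi_\Gamma,\quad h\circ\Pi_{\Sigma_0}=\Pi_\Delta\circ\phi,\quad g^*\circ\Pi_\Sigma=\Pi_\Gamma\circ\phi,\quad h^*\circ\Pi_{\Sigma_0}=\Pi_\Sigma .$$

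**(D)** *$\mathsf D_m\circ\mathsf D_n=\mathsf D_n\circ\mathsf D_m$, where $\gcd(m,n)=1$ and $p\nmid mn$.*

**(M)** *For integers $s,s^*\ge2$ prime to $p$ with $s+s^*=r$, and $b,b^*\in K^\times$ with $b+b^*=1$,*
$$g=x^s(x-b)^{s^*},\qquad h=bx^r+b^*x^{s^*}(x-1)^s,$$
$$g^*=x^{s^*}(x-b^*)^s,\qquad h^*=b^*x^r+bx^s(x-1)^{s^*}.$$

The possible $\phi$ are written out in Section 3.3. Family (A) contains Ritt's identity $x^d\circ x^jq(x^d)=x^jq^d\circ x^d$ and the additive and subadditive swaps. Family (M) is the multiply original family of Blankertz, von zur Gathen & Ziegler (2013). They report that it also occurs in unpublished work of Beals and Zieve, and that it can be derived from an example of Avanzi & Zannier (2003).

We first check that these are swaps. This is classical for (D). In (A), put $\xi=\phi(\omega)$ for a transcendental $\omega$. Then $M=K(\xi)^\Delta$ and $N=K(\omega)^\Sigma$ have compositum $K(\omega)^{\Sigma_0}$. Its degree over $N$ is $[\Sigma:\Sigma_0]=[\Gamma:\Delta]$, as required.

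In (M), put $v=bx^s+b^*(x-1)^s$. Then $h=x^{s^*}v$ and $h^*-b^*=(x-1)^{s^*}v$, and symmetrically for $h^*$ and $h-b$. This proves the identity and shows that $x/(x-1)\in K(h,h^*)$. The left components are equivalent to
$$x^s(x-1)^{s^*}\quad\text{and}\quad c\,x^s(x-1)^{s^*},\tag{3.5}$$
where $c=(1-1/b)^r$ runs through $K\setminus\{0,1\}$. All four components have derivatives of degree $r-2$, so they are indecomposable.

To prove that the list is complete, we single out a class of polynomials that contains a left component of every remaining swap. We then determine this class and the partners of its members.

**Definition 3.6.** A polynomial $g$ is *rigid* if $K(\beta,\beta')$ is polynomial for all roots $\beta,\beta'$ of $g-t$.

By Lemma 3.3(1), this means $[\pi,\pi]=\langle\pi,\pi\rangle_G$. By Lemma 3.3(2), it means that the irreducible constituents of $\pi$ are orthonormal for $[\ ,\ ]$. Affine polynomials are rigid, and so are right components of rigid polynomials.

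**Lemma 3.7.** *In a swap with $p\mid m$ and $p\mid n$, one of $g$ and $g^*$ is rigid.*

*Proof.* The compositum is polynomial, so $[\pi,\pi^*]=1=\langle\pi,\pi^*\rangle_G$. By Lemma 3.3(2), $[\chi,\psi]=\langle\chi,\psi\rangle_G$ for all irreducible constituents $\chi$ of $\pi$ and $\psi$ of $\pi^*$. This value is zero unless $\chi=\psi=1$.

Suppose neither polynomial is rigid. Then there is a character $\chi$, a sum of one or two nontrivial constituents of $\pi$, with $[\chi,\chi]\le0$. Choose $\psi$ likewise for $\pi^*$. The class function $\theta=\psi(1)\chi-\chi(1)\psi$ vanishes at $1$, and
$$[\theta,\theta]=\psi(1)^2[\chi,\chi]+\chi(1)^2[\psi,\psi]\le0 .$$
By Lemma 3.3(3), $\theta$ vanishes on $P$. So $\chi$ and $\psi$ are proportional on $P$.

Counting orbits gives
$$\langle\pi,\pi^*\rangle_P=(mn)_{p'}=\langle\pi,1\rangle_P\langle1,\pi^*\rangle_P .$$
Thus $\pi$ and $\pi^*$ share no nontrivial constituent on $P$. It follows that $P\subseteq\ker\chi$.

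Let $M_1$ be the subfield of $M$ fixed by the normal closure of $P$. Its permutation character contains the constituents of $\chi$, so $M_1$ is not rigid. Its degree is prime to $p$, hence prime to $n$ by Lemma 3.2. Apply Fact 3.1 to the swap formed by $M_1$ and $N$. The first case is impossible because powers are rigid. The second is impossible because $p\mid n$. ∎

Call $g$ *special* if it has degree $r$, the group $I$ is doubly transitive on $Z$, and $0$ is the only finite branch point, with a type $(e^k,s)$ such that
$$p\nmid es,\quad\gcd(e,s)=1,\quad\text{and either}\quad k=1,\ e,s\ge2\quad\text{or}\quad k\ge2,\ s=2 .$$

**Lemma 3.8.** *Let $g$ be rigid with $p\mid m$. Up to linear composition, $g=g_0^\delta$, where $g_0$ is subadditive or special.*

*Proof.* *Step 1. If the parts at a finite branch point $c$ have gcd $1$, then the type is $(e^k,1)$ or $g-c$ is special.*

Let $\kappa=\langle\pi,\pi\rangle_G\ge2$. By (3.2),
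$$\sum_cD_c(g,g)=m-\kappa.\tag{3.6}$$
Taking $g^*=g$ in Lemma 3.4, we get $\sum_iw(e_i)\le-2$.

Suppose there is a good part $e>1$, occurring $k$ times. Let $s$ be the part that it does not divide, so that $\gcd(e,s)=1$. A further part $le$ with $l\ge2$ would satisfy
$$w(le)\ge k(l-1)e-\gcd(l,s)\ge k.$$
For $l=e=2$, the second inequality uses that $s$ is odd. Such parts would force $\sum_i w(e_i)\ge-1$. So the type is $(e^k,s)$, and
$$T_c=k(e+s-2)=m-2+(k-1)(s-2).$$
Hence either $s=1$, or else $T_c=m-2$ and one of $k=1$, $s=2$ holds.

Suppose instead that the only good part is $1$. It occurs $k\ge2$ times. Every other part $e$ has $w(e)\ge(k-1)(e-1)-1\ge k-2$. So the type is $(1^k,2)$ or $(2^j,1,1)$, and again $T_c=m-2$.

Assume now that the type is not of the form $(e^k,1)$. Then $\kappa=2$ and $D_c=T_c$ by (3.6). Rigidity makes $I$ transitive on each $G$-orbit of pairs, so $I$ is doubly transitive. Its normal subgroup $P$ acts nontrivially, hence transitively, and $m$ is a power of $p$.

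If some part were divisible by $p$, then $G_{c,1}$ would move a root. It also fixes the roots in an inertia orbit of length prime to $p$. This would give $D_c>T_c$ by (3.1). So all parts are prime to $p$, which excludes $(2^j,1,1)$.

Finally, double transitivity makes $g$ indecomposable. Any other finite branch point $c'$ therefore has parts of gcd $1$, and so $T_{c'}>0$. This contradicts (3.6). Thus $g-c$ is special.

*Step 2. Removing a power.* Assume no $g-c$ is special. By Step 1, every finite branch point has a type $(e^k,1)$ or has parts with a common divisor greater than $1$. Either way it contributes at least $(m-1)/2$ to $\deg g'\le m-2$. So we may assume there is no finite branch point other than $0$.

Write $g=g_0^\delta$ with $\delta$ maximal. Then $g_0$ is rigid, $p\mid\deg g_0$, and $g_0$ has no finite branch point other than $0$. By Step 1 it is special, or has type $(e^k,1)$ at $0$ for some $e\ge1$.

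*Step 3. The type $(e^k,1)$.* Here $p\nmid e$. After a shift, $g_0=xq^e$, and $g_0'$ is a constant multiple of $q^{e-1}$. Thus $a=xq(x^e)$ satisfies $a^e=g_0(x^e)$ and $a'\in K^\times$.

Let $\gamma\ne\gamma'$ be roots of $a-t^{1/e}$. Then $\beta=\gamma^e$ and $\beta'=\gamma'^{\,e}$ are distinct roots of $g_0-t$. By rigidity, the integral closure of $K[t]$ in $K(\beta,\beta')$ is a polynomial ring $K[\omega]$. The polynomials $\beta$ and $\beta'$ in $\omega$ are coprime, because $(g_0(x)-g_0(y))/(x-y)$ vanishes at $(\beta,\beta')$ but not at $(0,0)$. Since $\beta q(\beta)^e=\beta'q(\beta')^e$, both are $e$-th powers. Hence $\gamma'-\gamma\in K[\omega]$.

The differences $\gamma'-\gamma$ are integral over $K[t]$, and their product over $\gamma'$ is a nonzero constant. Each is therefore a unit of the corresponding ring $K[\omega]$, that is, a constant. So $a$ is invariant under $\deg a$ translations, and is additive. ∎

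**Lemma 3.9.** *A swap in which $g$ is a power of a special polynomial and $p\mid n$ belongs to family (M).*

*Proof.* First let $g=x^sq^{e_0}$ itself be special, with $k_0=\deg q$.

*Step 1. Reduction to parts of gcd $1$.* Write $g^*=(g_1^*)^d$ with $d$ maximal, and put $z=g_1^*(h^*(\alpha))$. The extension $M(z)\mid M$ is cyclic and polynomial of degree $d$. So $d$ divides all but at most one of the parts of $g$. After interchanging $e_0$ and $s$ if necessary when $k_0=1$, we have $d\mid e_0$.

Put $e=e_0/d$, $k=dk_0$ and $g_1=x^sq(x^d)^e$. Over $K(z)$, the fields $M(z)$ and $N$ form a swap
$$g_1\circ h_1=g_1^*\circ h^*,\qquad h=h_1^d .$$
The only finite branch point of $g_1$ is $0$, with type $(e^k,s)$. The parts of $g_1^*$ at $0$ have gcd $1$, and $p$ divides $n_1=\deg g_1^*$. Define $w^*$ like $w$, with the two sides interchanged. By (3.3) and (3.4),
$$k\,w(e)+w(s)\le-2,\qquad\sum_jw^*(e_j^*)\le-2.\tag{3.7}$$
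Let $\tau$ be the number of good parts of $g_1^*$. Lemma 3.4 gives $\tau\ge2$.

*Step 2. The case $k=1$.* Here $d=1$, and both $e$ and $s$ are good. A good part of $g^*$ divides $e$ or $s$. A part dividing $e$ is not divisible by $s$, so there is at most one such part. The same holds with $e$ and $s$ interchanged. It follows that the good parts are exactly $e$ and $s$.

Any other part $e^*$ is divisible by $es$ and has $w^*(e^*)=e^*-e-s>0$. This contradicts (3.7). So the left components are as in (3.5), with $c\ne1$ by linear disjointness.

*Step 3. The possible types for $k\ge2$.* By (3.7), $e$ is good and $w(s)\le k-2$. The good parts of $g_1^*$ are those dividing $e$. They are coprime to $s$, so
$$w(s)\ge\tau(s-1)-s,\qquad\text{and hence}\qquad(\tau-1)(s-1)\le k-1.\tag{3.8}$$
Write any other part as $e^*=l\gcd(e,e^*)$ with $l\ge2$. Then
$$w^*(e^*)=k(l-1)\gcd(e,e^*)-\gcd(l,s)\ge k-2 .$$
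If such a part exists, (3.7) gives $\tau\ge k$, and (3.8) gives $\tau=k$ and $s=2$. Then $p$ is odd, and $k$ divides $r-2$, so $k\ge3$ and $p\nmid k$. Thus there is exactly one such part, and it equals $2$. Since $e$ is good, the type of $g_1^*$ is
$$(e^{\tau-1},1)\qquad\text{or}\qquad(e^k,2).$$
We exclude both.

*Step 4. The type $(e^{\tau-1},1)$.* Work over $K(z)$. From (3.2), (3.3) and (3.8),
$$D_\infty(g_1,g_1^*)\le r-1-T_0=k-1-w(s)\le k-(\tau-1)(s-1).$$
The groups $G_{\infty,i}$ with $i\ge1$ do not change on passing from $K(t)$ to $K(z)$, and they act on the roots of $g_1-z$ as they do on $Z$. They are normal in the original doubly transitive group $I$, so each acts trivially or transitively.

The bracket in (3.1) is $0$ for a trivial action and at least $r-n_1$ for a transitive one. For the pair $(g_1,x)$ the corresponding brackets are $0$ and $r-1$. Moreover $D_\infty(g_1,x)=r-1-\deg g_1'=k$. Therefore
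$$D_\infty(g_1,g_1^*)\ge k\,\frac{r-n_1}{r-1}=k-(\tau-1)\frac{ke}{r-1}>k-(\tau-1).$$
This contradicts $s\ge2$.

*Step 5. The type $(e^k,2)$.* Now $n_1=r$ and $T_0=r-2$, so $\deg(h^*)'=r-2$ by (3.4). Extend the degree in $\alpha$ to $L$ by means of the fixed infinite place.

Let $\alpha'=\alpha+\varepsilon$ satisfy $h^*(\alpha')=h^*(\alpha)$ with $\varepsilon\neq0$. For $1\le j<r$, the coefficient of $y^j$ in $h^*(\alpha+y)$ has degree at most $r-1-j$, with equality for $j=1$. The Newton polygon gives
$$\deg\varepsilon=1-\frac1{r-1}.$$
The roots $\beta=h(\alpha)$ and $\beta'=h(\alpha')$ of $g-t$ are distinct, because $K(h,h^*)=K(x)$. Since $I$ is doubly transitive,
$$\deg(\beta'-\beta)=\frac{\deg g'(\beta)}{r-1}=\frac{dr(r-1-k_0)}{r-1}\equiv-\frac k{r-1}\pmod{\mathbb Z}.$$
In the product $\beta'-\beta=\prod_{\zeta\in\mu_d}(h_1(\alpha')-\zeta h_1(\alpha))$, the factors with $\zeta\ne1$ have degree $r$. So the degree of $h_1(\alpha')-h_1(\alpha)$ satisfies the same congruence.

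Subtract a constant multiple of $h^*$ from $h_1$ to obtain a polynomial $u$ of degree less than $r$. Write $u(x+y)=\sum_j u_j(x)y^j$. Then
$$h_1(\alpha')-h_1(\alpha)=\sum_{j=1}^{r-1}u_j(\alpha)\varepsilon^j .$$
A nonzero $j$-th term has degree congruent to $-j/(r-1)$. These classes are distinct, so the term $j=k$ has the largest degree. But $u_{k-1}'=ku_k$ with $p\nmid k$, and so $\deg u_{k-1}\geq\deg u_k+1$. Since $\deg\varepsilon<1$, the term $j=k-1$ has larger degree. This is a contradiction.

*Step 6. Powers.* Finally let $g=g_0^\delta$ with $g_0$ special, and put $z=g_0(h(\alpha))$. The fields $M$ and $N(z)$ form a swap over $K(z)$, with left components $g_0$ and, say, $g_0^*$. By Steps 1–5, $g_0^*$ has exactly two roots, of different multiplicities. The cyclic extension $N(z)\mid N$ provides a linear polynomial $\sigma$ with $g_0^*\circ\sigma=\zeta g_0^*$, where $\zeta$ has order $\delta$. Then $\sigma$ fixes both roots, so $\sigma=x$ and $\delta=1$. ∎

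*Proof of Theorem 3.5.* If $p\nmid m$ or $p\nmid n$, use Lemma 3.2 and Fact 3.1. Otherwise use Lemmas 3.7–3.9 and Lemma 2.3. We obtain (D), or (M), or a swap with an affine left component, say $g$.

In the last case, let $K(\xi)$ be the splitting field of $g-t$, with group $\Gamma$, and let $\Delta$ be the subgroup fixing $M$. The Galois closure of $K(\alpha)\mid N$ is $N(\xi)$. Restriction embeds its group $\Sigma$ in $\Gamma$, and linear disjointness gives $\Gamma=\Delta\,\iota(\Sigma)$. By Lemma 2.3 applied to $h^*$, the field $N(\xi)=K(\omega)$ is polynomial. Writing $\xi=\phi(\omega)$ yields (A). ∎

### 3.3. Parametrization

In (A), choose coordinates such that $\Sigma=W\rtimes\mu_e$ and $\iota(\zeta x)=\zeta^jx$, with $0\le j<e$ and $\gcd(j,e)=1$. Let $a=\prod_{b\in W}(x-b)$.

**Proposition 3.10.** *The possible $\phi$ are the polynomials*
$$\phi=\lambda+u\circ a$$
*with nonzero derivative. Here $u\in x^jK[x^e]$, and $\lambda$ is additive of degree less than $|W|$, injective on $W$, and satisfies $\lambda(\zeta x)=\zeta^j\lambda(x)$ for $\zeta\in\mu_e$.*

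*Proof.* The embedding $\iota$ sends translations to translations, say $\iota(x+b)=x+\lambda(b)$. Interpolate $\lambda$ by a polynomial of degree less than $|W|$. Its additivity and homogeneity hold on $W$, hence identically. Now $\phi-\lambda$ is invariant under $W$, so it equals $u\circ a$ for some $u$. Since $a(\zeta x)=\zeta a(x)$, we get $u\in x^jK[x^e]$. The converse follows by substitution. ∎

**Corollary 3.11.** *Consider a swap in which $m$ and $n$ are powers of $p$ and $g$ is $e$-subadditive, with $g(x^e)=\tilde a^e$.*

1. *If $\Gamma$ is the monodromy group of $g$, then $\iota(\Sigma)=\Gamma$. The swap arises from*
$$\tilde a\circ(\lambda+u\circ a)=(\tilde\lambda+\tilde a\circ u)\circ a,\qquad\text{where }\ \tilde a\circ\lambda=\tilde\lambda\circ a,\tag{3.9}$$
*by replacing each of the four components $v$ with the polynomial $\bar v$ defined by $\bar v(x^e)=v^e$.*
2. *If $m=n$, all four components can be taken $e$-subadditive.*
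3. *If $g^*$ is affine, it has the same parameter $e$ and the same finite branch points as $g$.*

*Proof.* We have $\Gamma=\ker\tilde a\rtimes\mu_e$ and $\Delta=\mu_e$. The index of $\iota(\Sigma)$ in $\Gamma$ divides both $e$ and $n$, so it is $1$. Choose $\omega$ such that $\Sigma_0=\mu_e$ and $\phi(0)=0$. The additive polynomial $\tilde a\circ\lambda$ vanishes on $W$, so it equals $\tilde\lambda\circ a$ with $\tilde\lambda$ additive. The fields $M$, $N$, $K(\alpha)$ are generated by $\phi(\omega)^e$, $a(\omega)^e$, $\omega^e$. This gives (1).

If $m=n$, then $u$ is a constant multiple of $x$, which gives (2).

For (3), let $e^*$ be the parameter of $g^*$. By (1), $g^*$ has the form $x^jq^e$. It is not a monomial, since its degree is a power of $p$ and its derivative is nonzero. So if $e>1$, then $0$ is the finite branch point of $g^*$ and $e\mid e^*$. Symmetry finishes the proof. ∎

## 4. Indecomposable left components

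Not every collision is a swap. For odd $p$, the polynomial $(x^p-x)^2$ has the right components $x^2$ and $(x+1)^2$; see Beals, Wetherell & Zieve (2009). To find all such collisions we combine Theorem 3.5 with the factorization $G=HI$, on which Guralnick & Saxl (1995) based their study of monodromy groups.

### 4.1. Preliminaries

**Fact 4.1** (Guralnick 1983, Theorem 1). *Let a nonabelian finite simple group $S$ have a proper subgroup of prime power index $r$. Then this subgroup is maximal. Moreover, $S$ is $\mathrm{Alt}(r)$, or $\mathrm{PSL}_d(q)$ with $r=(q^d-1)/(q-1)$, or one of $\mathrm{PSL}_2(11)$, $\mathrm M_{11}$, $\mathrm M_{23}$, $\mathrm{PSU}_4(2)$.*

Let $\mathcal S$ be the finite set consisting of the following simple groups:

- the sporadic groups, and $\mathrm{Alt}(d)$ for $d\le32$;
- $\mathrm{PSL}_2(q)$ for $q\le59$, $\mathrm{PSL}_3(q)$ for $q\le8$, and $\mathrm{PSU}_3(8)$;
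- the socles in Table 1.2 of Li & Xia (2022), among them $\mathrm{PSU}_4(2)$.

No prime greater than $73$ divides the order of a group in $\mathcal S$. We write $U^{(\infty)}$ for the last term of the derived series of $U$.

**Fact 4.2** (Li & Xia 2022, Theorem 1.1 with its remarks, and Propositions 4.1 and 4.3). *Let an almost simple group with socle $S\notin\mathcal S$ be a product $UJ$, with $J$ solvable and $S\not\subseteq U$. Put $U_0=U\cap S$. Then one of the following holds.*

*(a) $S=\mathrm{Alt}(d)$, and $\mathrm{Alt}(d-j)\subseteq U_0\subseteq\mathrm{Sym}(d-j)\times\mathrm{Sym}(j)$ with $j\in\{1,2\}$.*

*(b) $S=\mathrm{PSL}_2(q)$. One of $U_0$ and $J\cap S$ has a normal subgroup of order $q$, and the other lies in a dihedral group of order $2(q+1)/\gcd(2,q-1)$.*

*(c) $S$ is another classical group, and $U_0^{(\infty)}$ is the nontrivial normal subgroup listed in their Table 1.1. Its order is determined by $S$, except that $\mathrm{PSL}_4(q)$ allows both $q^3{:}\mathrm{SL}_3(q)$ and $\mathrm{PSp}_4(q)$.*

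Neither of the last two groups embeds in the other, as their orders show.

### 4.2. The elementary collisions

**Theorem 4.3.** *Let $f=g\circ h=g^*\circ h^*$ be a collision in which $g$ and $g^*$ are nonlinear and indecomposable, $K(h)\ne K(h^*)$, and $K(h,h^*)=K(x)$. Up to equivalence, one of the following holds.*

*(i) It is a swap.*

*(ii) $g=g^*$ is $e$-subadditive with $g(x^e)=a^e$ and $e>1$. Moreover $h=x^e$ and $h^*=(x+b)^e$, for a root $b\ne0$ of $a$.*

*(iii) $f=f\circ\sigma$, and either $(g^*,h^*)=(g,h\circ\sigma)$ or $h^*=x\cdot\sigma(x)$. Here*
$$g=x^s(x-1)^{r-s},\qquad h=x^r-x^{r-s}(x-1)^s,\qquad\sigma=1-x,$$
*with $1<s<r-1$ and $p\nmid s$, or*
$$g(x^e)=(x^2+a)^e,\qquad h(x^e)=\Bigl(\frac{x-a/x}2\Bigr)^e,\qquad\sigma=-x,$$
*with $p$ and $e$ odd, $p\nmid e$, and $a\in x^2K[x^e]$ additive and nonzero.*

*(iv) $p\le73$, and the monodromy group of $f$ lies between $S^k$ and $\mathrm{Aut}(S^k)$, for some $S\in\mathcal S$ and $k\le2$.*

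*If $\deg f$ is a power of $p$, then (i) holds.*

*Proof.* Take $L$ to be the splitting field of $f-t$, and assume that (i) fails. Then $A$ and $B$ are distinct maximal subgroups with $A\cap B=H$ and $AB\ne G$. A normal subgroup of $G$ inside $A$ must therefore lie in $B$, hence in $H$, and so it is trivial. The same holds for $B$. In particular:

$(*)$ No nontrivial subgroup of $A$ is normalized by both $A$ and $B$.

By Lemma 3.2, $\gcd(m,n)$ is a power of $p$. It exceeds $1$, since $AB\ne G$. Let $R$ be a minimal normal subgroup of $G$, so that $RA=RB=G$. Put $C=RH$.

*Step 1. Abelian $R$.* Here $A$ and $B$ are complements of $R$, and $m=n=|R|$ is a power of $p$. We have $C\cap A=C\cap B=H$, so $C\ne G$. By $(*)$, the core of $C$ meets $A$ trivially, and so it equals $R$.

The fields $L^C$ and $M$ form a swap, with monodromy groups $G/R\cong A$ and $G$. It is not in (M), since these groups have different orders. It is not in (D), since $p\mid m$. So $M$ or $L^C$ is affine.

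If $L^C$ is affine, then $A$ embeds in $\mathrm{AGL}_1(K)$. It acts faithfully and irreducibly on $R$, so it has no nontrivial normal $p$-subgroup and is cyclic. Then $R$ is the additive group of a finite field on which $A$ acts by multiplication, and $M$ is affine by Lemma 2.3.

In both cases, then, $L$ is polynomial and $G=R\rtimes\mu_e$. The groups $A$ and $B$ are the stabilizers of two points in one $R$-orbit, and $H=1$. This is (ii), and $\deg f$ is not a power of $p$.

*Step 2. Notation for nonabelian $R$.* Let $R=S_1\times\dots\times S_k$ with $S_i\cong S$ simple. For a subgroup $U$, let $U_i$ be the projection of $U\cap R$ to $S_i$. Both $A$ and $B$ permute the factors transitively.

If $A_i\ne S_i$, the maximality of $A$ gives $A\cap R=\prod A_i$. If in addition $A_i\neq1$, it also gives $N_{S_i}(A_i)=A_i$. If $A_i=S_i$, then $A\cap R$ is a product of full diagonal subgroups, each involving at least two factors, and $|S|$ divides $m$. The same statements hold for $B$.

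Since $|S|$ does not divide both $m$ and $n$, we may assume $1\ne A_i\ne S_i$. Then $R$ is not regular on $G/A$, so its centralizer is trivial and $G\subseteq\mathrm{Aut}(R)$.

We need an observation about a prime $\ell\ne p$ and a group $U\supseteq H$. We have $RU=U(I\cap RU)$. So suitable Sylow $\ell$-subgroups $U_\ell$ and $I_\ell$ of the two factors have as their product a Sylow subgroup of $RU$ (Huppert 1967, VI.4.6). This product also equals $QU_\ell$, where $Q=\prod Q_i$ is its intersection with $R$. The group $I_\ell$ is cyclic. Hence:

$(**)$ $Q$ is Sylow in $R$, and $Q\cap U$ is Sylow in $R\cap U$. Some map $y\mapsto y_0\,uyu^{-1}$, with $y_0\in Q$ and $u\in U_\ell$, induces a single cycle on $Q/(Q\cap U)$.

*Step 3. The case $B_i=S_i$.* Here $n=|S|^j$ with $j\ge k/2$, so $\deg f$ is not a power of $p$. Every prime factor of $m$ divides $n$, so $r=[S_1:A_1]$ is a power of $p$.

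Let $d_\ell$ be the minimal number of generators of a Sylow $\ell$-subgroup of $S$. Apply $(**)$ to $B$. With $\Phi(Q)$ the Frattini subgroup, we get an affine map that is a single cycle on the $\mathbb F_\ell$-space $Q/(Q\cap B)\Phi(Q)$. This space has dimension $d\ge jd_\ell$. A unipotent matrix of size $d+1$ can have order $\ell^d>1$ only if $\ell^{d-1}\le d$. Thus
$$jd_\ell\le1\ \text{ for odd }\ell\ne p,\qquad jd_2\le2\ \text{ if }p\ne2 .$$
Since $|S|$ has at least three prime factors, we get $j=1$ and $k=2$. If $S\in\mathcal S$, then (iv) holds, because $p$ divides $|S|$.

Otherwise use Fact 4.1. A group $\mathrm{Alt}(r)$ with $r>32$ has noncyclic Sylow $3$- and $5$-subgroups, so it is excluded. For $\mathrm{PSL}_d(q)$ of characteristic $\ell$, we have $\ell\ne p$ and $\ell^{d_\ell}\ge q^{d-1}$. This leaves $S=\mathrm{PSL}_2(\ell)$ with $p=2$ and $r=\ell+1>59$.

In that case $P$ is transitive on $m=r^2$ points and $[G:R]$ divides $8$. So $|P\cap R|>r$, which is the order of a Sylow $2$-subgroup of $S$. Both projections of $P\cap R$ are therefore nontrivial. Since $\ell\mid n$, the group $I\cap R$ contains an element of order $\ell$. Hence an element of order $\ell$ in $\mathrm{PSL}_2(\ell)$ normalizes a nontrivial $2$-subgroup. This is impossible, because the proper subgroups of order divisible by $\ell$ lie in Borel subgroups, which have odd order here.

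*Step 4. If $B_i\neq S_i$, then $H$ is transitive on the factors.* Otherwise $R=R'\times R''$, with both factors nontrivial and normalized by $H$. The groups $R'(A\cap C)$ and $R'(B\cap C)$ are proper in $C$ and contain $R'H$. The same holds for $R''$.

The fixed fields of $R'H$ and $R''H$ form a swap over $L^C$, and both monodromy groups are nonsolvable. By Theorem 3.5 this swap is in (M), so $R'H$ and $R''H$ are maximal in $C$. Thus $R'(A\cap C)=R'(B\cap C)$, and likewise for $R''$. Intersecting with $R$ gives $A_i=B_i$ for all $i$, contrary to $(*)$.

*Step 5. The bound on $k$.* By Step 4 and $(*)$, we have $A_1\ne B_1$. So $H_1\subseteq A_1\cap B_1$ is not maximal in $S_1$. By Fact 4.1, some prime $\ell\ne p$ divides $[S_1:H_1]$, and hence divides $\deg f$. This completes the proof of the last assertion of the theorem.

Let $\ell^c$ be the $\ell$-part of $[S_1:H_1]$, and apply $(**)$ to $H$. We obtain a single cycle on $\prod\Omega_i$, where $\Omega_i$ is $Q_i$ modulo the projection of $Q\cap H$. Here $|\Omega_i|\ge\ell^c$. A permutation of $\ell$-power order that respects the product structure has order at most $k\max_i|\Omega_i|$. So $\ell^{c(k-1)}\le k$. Therefore $k=1$, or else $k=2$ and $[S_1:H_1]$ is twice a power of $p$. If $S\in\mathcal S$, then (iv) holds.

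*Step 6. The case $S\notin\mathcal S$.* Let $H^\circ$ and $I^\circ$ be the normalizers of $S_1$ in $H$ and in $I\cap C$. Let $\overline H$ and $J$ be their images in $\mathrm{Aut}(S_1)$.

The group $I\cap C$ is transitive on $\prod_i S_i/H_i$. It follows that $I^\circ$ is transitive on $S_1/H_1$. Indeed, if $I^\circ$ has index $2$ and has $o$ orbits on one factor, then it has $o$ orbits on the other, and $o^2\le2$. Hence $S_1\overline H=(H_1\overline H)J$.

We also have $\overline H\cap S_1\subseteq A_1\cap B_1$. This is clear for $k=1$. For $k=2$, the groups $A_1$ and $B_1$ contain $H_1\ne1$, so they are self-normalizing. Thus Fact 4.2 applies to $H_1\overline H$, $A_1\overline H$ and $B_1\overline H$, with the same solvable factor $J$. Their intersections with $S_1$ are a group $U_0\subseteq A_1\cap B_1$, and $A_1$ and $B_1$ themselves.

In case (c), we get $A_1^{(\infty)}=U_0^{(\infty)}=B_1^{(\infty)}\ne1$. The product of the $H$-conjugates of this group violates $(*)$.

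In case (b), suppose $J\cap S_1$ has a normal subgroup of order $q$. Then $A_1$ and $B_1$ lie in dihedral groups, so $q(q-1)/2$ divides $\gcd(m,n)$. This is impossible. Otherwise $U_0$, $A_1$ and $B_1$ have the same normal Sylow subgroup of order $q$, and $(*)$ is violated again.

In case (a), the groups $A_1$ and $B_1$ are distinct, self-normalizing, and contain a common $\mathrm{Alt}(d-2)$. So they are two of the stabilizers of $1$, of $2$, and of $\{1,2\}$. Then $d(d-1)$ divides $[S_1:H_1]$, which forces $k=1$. We may assume that $A$ is a point stabilizer in $G\in\{\mathrm{Alt}(d),\mathrm{Sym}(d)\}$. Then $K(\alpha)=K(\beta,\beta')$ for two distinct roots of $g-t$, and $N$ is $K(\beta')$ or the fixed field of their interchange. Thus $g$ is rigid, indecomposable and not affine. It is special by Lemma 3.8.

*Step 7. The formulas in (iii).* Suppose the special type has two parts. Then $g=x^s(x-1)^{s^*}$ with $s^*=r-s$. With $v_j=x^j-(x-1)^j$, the stated $h$ gives
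$$g\circ h=\pm(x^2-x)^{ss^*}v_s^s\,v_{s^*}^{s^*},$$
which is invariant under $1-x$.

Otherwise $g=x^2q^e$. After scaling, $\hat g=x^2q(x^e)$ has derivative $2x$. Fix a root $\gamma$ of $\hat g-t^{1/e}$, and normalize the degree at infinity by $\deg\gamma=1$. For the other roots $\gamma'$, the ratio $\gamma'/\gamma$ takes the value $1$ at infinity, since $\deg\hat g$ is a power of $p$. By double transitivity, $\deg(\gamma'^{\,e}-\gamma^e)$ does not depend on $\gamma'$. Hence neither does $\deg(\gamma'-\gamma)$.

The product of these differences is a constant times $\hat g'(\gamma)=2\gamma$, so each has degree $1/(r-1)$. For $j\ge2$, the coefficient of $y^j$ in $\hat g(\gamma+y)$ thus has degree less than $1$, and is constant. So $a=\hat g-x^2$ is additive. The two polynomials $(\pm x-a/x)/2$ have difference $x$ and sum $-a/x$, so $\hat g$ takes the same value on them. Thus $g\circ h$ is even for the stated $h$.

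In both cases $\deg h=r-1$, and $h$ and $h\circ\sigma$ are distinct roots of $g(y)-g(h)$. By double transitivity they generate $K(x)$, and $\sigma$ interchanges them. This is (iii). ∎

**Corollary 4.4.** *If $p>73$, any two complete decompositions of a polynomial with nonzero derivative are connected by linear changes and identities from (i)–(iii).*

*Proof.* Use induction on the degree. Let $g$ and $g^*$ be the leftmost components. If their fields agree, cancel them. Otherwise their compositum gives $f=g\circ h\circ v=g^*\circ h^*\circ v$, where $g\circ h=g^*\circ h^*$ is as in Theorem 4.3. Apply the induction hypothesis to $h\circ v$ and $h^*\circ v$. ∎

**Example 4.5.** Case (iv) does occur. Let $p=11$, and let $\mathrm{PSL}_2(11)$ act on the projective line. A subgroup $\mathrm{Alt}(4)$ is regular on $\mathbb P^1(\mathbb F_{11})$, so it defines a polynomial of degree $55$. It lies in two subgroups $\mathrm{Alt}(5)$, which give two left components of degree $11$. Compare the examples of degree $55$ in Guralnick & Zieve (2010).

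## 5. Decompositions of polynomials of degree $p^\nu$

At degree $p^2$, every collision of two different proper decompositions is a swap for reasons of degree. We now show that swaps account for all collisions at every power of $p$.

**Theorem 5.1.** *Let $f=g\circ h=g^*\circ h^*$ be a collision whose degree is a power of $p$. Suppose that neither of $K(h)$ and $K(h^*)$ contains the other. Then*
$$g=u\circ g_0,\quad g^*=u\circ g_0^*,\quad h=h_0\circ v,\quad h^*=h_0^*\circ v$$
*for some polynomials $u$ and $v$, where $g_0\circ h_0=g_0^*\circ h_0^*$ is a swap. Up to equivalence, this swap belongs to (M) or arises from (3.9).*

*Proof.* By Theorem 3.5, Lemma 2.3 and Corollary 3.11, it suffices to prove $AB=BA$ for all groups $A,B$ between $H$ and $G$. Take a counterexample of least degree. Then $A\cap B=H$ and $\langle A,B\rangle=G$, and any two groups in a proper subinterval of $[H,G]$ permute.

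Suppose $U\supseteq H$ and $L^U$ is affine. Then $U/\mathrm{core}(U)$ has order prime to $p$, so $U=H\,\mathrm{core}(U)$. Such a group permutes with every group containing $H$. Consequently neither $M$ nor $N$ is affine.

Choose maximal subgroups $A'\supseteq A$ and $B'\supseteq B$, with fixed fields $M'$ and $N'$. They are distinct, so $A'B'=G$ by Theorem 4.3.

We have $A\cap B'=H$. Otherwise $(A\cap B')B$ is a group, by minimality in $[H,B']$. Its product $AB$ with $A$ is then a group, by minimality in $[A\cap B',G]$. Likewise $A'\cap B=H$. Put $D=A'\cap B'$.

*Case 1: $D\ne H$.* By minimality in $[H,A']$ and in $[D,G]$, both $AD$ and $(AD)B'$ are groups. So $AB'=G$, and likewise $A'B=G$. In particular $A\ne A'$ and $B\ne B'$.

Thus $M$ and $N'$ form a swap with compositum $K(\alpha)$. Since $M$ is decomposable and not affine, $N'$ is affine. Likewise $M'$ is affine. By Corollary 3.11(3), after translating $t$ their splitting fields are $M'(z)$ and $N'(z)$, for the same $z=t^{1/e}$.

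Now $K(\alpha,z)$ is the Galois closure of $K(\alpha)$ over $M$, and also over $N$. It is polynomial by Lemma 2.3, and it is Galois over $M\cap N=K(t)$. So $M$ is affine, a contradiction.

*Case 2: $D=H$.* Now $M'$ and $N'$ form a swap with compositum $K(\alpha)$. We may assume $A\ne A'$. Then a right component is decomposable, so the swap is not in (M). If $N'$ were affine, we would get $AB'=G$, and hence $[A:H]=[G:B']=[A':H]$. So $M'$ is affine.

Let $K(\xi)$ be its splitting field, with group $\Gamma$. By Corollary 3.11, the polynomial extension $K(\omega)=N'(\xi)$ is Galois over $N'$, with a group $\Sigma$ that restricts isomorphically to $\Gamma$. The degree of $K(\omega)\mid K(\xi)$ is a power of $p$. Since $[K(\xi):M']$ is prime to $p$, the field $M(\xi)$ lies strictly between $K(\xi)$ and $K(\omega)$. Choose a minimal field $E$ with $K(\xi)\subsetneq E\subseteq M(\xi)$.

The $\Sigma$-stable fields between $K(\xi)$ and $K(\omega)$ correspond to the fields between $K(t)$ and $N'$. There are only the two trivial ones. So $E$ has at least two conjugates under $\Sigma$, and together they generate $K(\omega)$.

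By Theorem 4.3, any two of these conjugates form a swap of equal degrees over $K(\xi)$. By (3.5) and Corollary 3.11, they all have the same set of finite branch points, and this set has at most one element. It is stable under the translations in $\Gamma$, so it is empty. The conjugates are therefore given by additive polynomials, and they are Galois over $K(\xi)$.

Hence $K(\omega)$ is Galois over both $K(\xi)$ and $N'$, and so over their intersection $K(t)$. Again $M$ is affine, a contradiction. ∎

**Corollary 5.2.** *Let $F$ be any field of characteristic $p$, with algebraic closure $K$. Let $f\in F[x]$ have degree $p^\nu$ and $f'\ne0$.*

1. *Over $K$, every collision of $f$ with $\deg g=\deg g^*$ and $K(h)\ne K(h^*)$ arises, as in Theorem 5.1, from (M) or from a swap of four subadditive polynomials.*
2. *Any two complete decompositions of $f$ over $F$ have the same length, and the same degrees up to order.*
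3. *Suppose $f$ is indecomposable over $F$ but decomposable over $K$. Up to linear composition over $K$, it is subadditive or is the composite in (M).*

*Proof.* Part (1) follows from Theorem 5.1 and Corollary 3.11(2).

Let $h$ be a monic right component of $f$ over $K$ with $h(0)=0$. Then $h(x)-h(\alpha)$ divides the separable polynomial $f-t$, so the coefficients of $h$ are separable over $F$. Hence the decompositions over $F$ correspond to the intermediate fields of $K(\alpha)\mid K(t)$ that are stable under $\mathrm{Aut}(K\mid F)$. These form a sublattice. The corresponding groups permute, so the lattice is modular and $[AB:B]=[A:A\cap B]$. The Jordan–Hölder argument gives (2).

For (3), let $E\ne K(t)$ be a minimal intermediate field. It has at least two conjugates under $\mathrm{Aut}(K\mid F)$, and they generate $K(\alpha)$. Any two of them form a swap.

Suppose $E$ is affine. By Corollary 3.11(3), the splitting fields of the conjugates are $K(\gamma_i)$, where $a_i(\gamma_i)=z$ for additive $a_i$ and one $z=(t-c)^{1/e}$. As in Lemma 2.3, they lie in one polynomial extension. So $f$ is affine, hence subadditive.

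If $E$ is not affine, two conjugates $E_1$ and $E_2$ form a swap in (M). A conjugate outside $E_1E_2$ would form with $E_1E_2$ a swap of unequal degrees with no affine left component. This contradicts Theorem 3.5. So $K(\alpha)=E_1E_2$. ∎

For $\nu=2$, part (1) is the classification of Blankertz (2011), read over $K$. Guralnick & Zieve (2010, after their Theorem 1.1) expected the polynomials in part (3) to be additive, subadditive, or in a family found by Beals and Zieve. I have not seen that unpublished work. Part (3) confirms the expectation provided their family is (M), as the report in Blankertz, von zur Gathen & Ziegler (2013) suggests.

What remains open is the list of collisions in Theorem 4.3(iv). Their degrees are bounded, and none of these degrees is a power of $p$.
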